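# Positive quotients of the tangent bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex projective manifold of dimension $n$, and let $T_X\to Q$ be a surjection onto a vector bundle of rank $r\ge1$. We assume nothing about the kernel. If $Q$ is ample, we prove that either the kernel is a contact structure, or $X=\mathbb P^n$ and $Q=T_X$. If $Q$ is nef, we prove that $\kappa(X)\le n-r$, which extends the Popa–Schnell theorem from trivial bundles to all nef bundles. If $Q$ is nef and big, then $X$ is rationally connected and $\mathbb P(Q)$ resolves a singular contact Fano variety. In particular, every holomorphic hyperplane field on a compact Kähler manifold with $b_2=1$ and $n\ge2$ is a contact structure.

## 1. Introduction

A *hyperplane field* on a complex manifold $X$ is an exact sequence of holomorphic vector bundles
$$0\to D\to T_X\xrightarrow{\ \theta\ }L\to0,\qquad \operatorname{rank}L=1 .$$
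Equivalently, it is a nowhere vanishing form $\theta\in H^0(X,\Omega^1_X\otimes L)$. It is a *contact structure* if $\dim X=2m+1$ and $\theta\wedge(d\theta)^m$ has no zero. We allow $m=0$.

For a vector bundle $Q$, we write $\mathbb P(Q)$ for the bundle of one-dimensional quotients and $\xi$ for its tautological line bundle. We call $Q$ ample, nef or big when $\xi$ is. The numerical dimension of a nef divisor is denoted by $\nu$. Manifolds are connected and of positive dimension.

### Known results

Demailly [Dem02] proved that, on a compact Kähler manifold, $D$ is integrable whenever $L^{-1}$ is pseudo-effective. Together with [KPSW], this reduced the classification of projective contact manifolds to the Fano case.

That classification was completed in 2026. Liu [Liu] treated non-projective Kähler manifolds. Contact Fano manifolds were shown to be *adjoint varieties*, that is, closed orbits in projectivized simple Lie algebras [OAI, HLW]; see also [Fu]. These results all assume that $D$ is everywhere maximally non-integrable.

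Two other theorems concern particular quotients of $T_X$.

* Mori [Mor] proved that if $T_X$ itself is ample, then $X\cong\mathbb P^n$.
* Popa and Schnell [PS] proved that if $T_X$ has a trivial quotient of rank $r$, then $\kappa(X)\le n-r$. There are logarithmic [Wei] and Kähler [Kah] versions. Quotients defined by smooth fibrations are the subject of [VZ] and later work.

Positive *subsheaves* of $T_X$ are well understood; see for instance [AW]. Quotients behave differently. Every projective manifold admits a map from $T_X$ to an ample line bundle that is surjective outside a finite set. A theorem about positive quotients must therefore use surjectivity at every point.

### New results

The first theorem is the counterpart of Demailly's for the opposite sign. A negative normal bundle forces integrability, and a positive one forces maximal non-integrability at every point.

**Theorem A.** *Let $X$ be a projective manifold of dimension $n$, and let $T_X\to Q$ be a surjection onto an ample vector bundle of rank $r\geq 1$. Then one of the following holds.*

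1. *$r=1$, the kernel is a contact structure, and $X$ is Fano.*
2. *$X\cong\mathbb P^n$ and $Q=T_X$.*

Combined with [OAI, HLW], this gives a complete classification. **The tangent bundle of a projective manifold has a nonzero ample quotient bundle if and only if the manifold is a projective space or an adjoint variety.**

**Theorem B.** *Let $X$ be a projective manifold of dimension $n$, and let $\Delta$ be a reduced simple normal crossing divisor, possibly zero. Let $\rho:X'\to X$ be a generically finite surjective morphism from a projective manifold, for example the identity. Suppose that $\rho^*T_X(-\log\Delta)$ has a nef quotient bundle $Q$ of rank $r\ge1$. Then:*

1. *$\kappa(X,K_X+\Delta)\le n-r$. If $K_X+\Delta$ is nef, then also $\nu(K_X+\Delta)\le n-r$.*
2. *If $K_X+\Delta$ is pseudo-effective, then $\nu(\xi)\le n-1$ on $\mathbb P(Q)$.*

Thus, on a manifold of general type, every holomorphic one-form with values in a nef line bundle has a zero. By [BDPP], part 2 is a uniruledness criterion: if $T_X$ has a nef quotient bundle with $\nu(\xi)\ge n$, then $X$ is uniruled.

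Both bounds are sharp. For part 1, take the product of an $r$-dimensional abelian variety and a manifold of general type. For part 2, take an abelian variety. The quotient need not be flat and the kernel need not be integrable, even when $K_X$ is nef. An example is $\sum p_i\,dq_i$ on $V\times A$, where $V\subset\mathbb P^{g-1}$ has ample canonical class and $A$ is a $g$-dimensional abelian variety.

**Theorem C.** *Let $X$ be a projective manifold, and let $Q$ be a nef and big quotient bundle of $T_X$. Then $X$ is rationally connected, and $\dim\mathbb P(Q)=2m+1$ is odd. There is a birational morphism $f:\mathbb P(Q)\to Z$ onto a normal projective variety with canonical singularities, and an ample line bundle $L_Z$, such that*
$$\xi=f^*L_Z,\qquad -K_Z\sim(m+1)L_Z .$$
*The smooth locus of $Z$ carries an $L_Z$-valued contact form, which pulls back to the tautological one-form of $\mathbb P(Q)$.*

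So $Z$ is a singular contact variety in the sense of Śmiech [Smi].

We give two applications with no positivity hypothesis on the normal bundle. The first removes the contact hypothesis from [Dem02, Corollary 3].

**Corollary D.** *Let $X$ be a compact Kähler manifold with $b_2(X)=1$ and $\dim X\ge2$. Every hyperplane field on $X$ is a contact structure. If one exists, then $X$ is Fano, and hence an adjoint variety by [OAI, HLW].*

**Corollary E.** *Let $X$ be a projective manifold of general type with $\dim X\ge2$. Let $\mathcal F$ be a regular holomorphic foliation of codimension one that has an invariant transverse measure, for example a compact leaf. Then its conormal bundle is nef of numerical dimension one.*

By Touzet's theorem [Tou], such a foliation is transversely hyperbolic. For surfaces this is due to Brunella [Bru], who does not need the measure.

### Methods and scope

There are two main arguments.

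The first is a pointwise rank bound for the curvature of $L$. It is modelled on Bott's vanishing theorem [Bot], which Martinet [Mar] extended to Pfaff systems. We apply it along the divisor where the contact condition fails. Bott vanishing is used on degeneracy loci in a similar way in Poisson geometry [Pol].

The second maps an exact Koszul complex to a logarithmic one. Combining a Koszul complex with Nakano vanishing when $K_X$ is ample is an older idea; see [Zh97]. The use of a pluricanonical divisor comes from [VZ, PS]; see also [Vil]. Our argument needs no fibration, Albanese map or Hodge modules, which is why it applies to twisted and non-integrable forms.

Theorem A uses Mori's theorem and does not reprove it. The 2026 preprints are used only to identify contact Fano manifolds as adjoint varieties. We do not classify the varieties $Z$ in Theorem C; for $Q=T_X$ that question belongs to the Campana–Peternell conjecture.

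## 2. The curvature of the normal bundle

Let $\theta:T_M\to L$ be a hyperplane field with kernel $D$ on a complex manifold $M$. The restriction of $d\theta$ to $D$ is a well-defined alternating form with values in $L$. The *class* of $\theta$ at $x$ is the odd number
$$\operatorname{cl}_x(\theta)=1+\operatorname{rank}\,(d\theta|_{D_x})\ \le\ \dim M .$$
The global section $\theta\wedge(d\theta)^k$ of $\Omega_M^{2k+1}\otimes L^{k+1}$ is nonzero at $x$ exactly when $\operatorname{cl}_x(\theta)\ge2k+1$.

**Proposition 2.1.** *The bundle $L$ has a smooth connection $\nabla$ with $\nabla^{0,1}=\bar\partial$ and with the following property. At every point $x$, the $(1,1)$-part of its curvature, viewed as a linear map $T^{0,1}_xM\to\Omega^{1,0}_{M,x}$, has rank at most $\operatorname{cl}_x(\theta)$.*

*Proof.* Since $\theta$ has no zero, there is a smooth section $R$ of $T_M\otimes L^{-1}$ with $\theta(R)=1$. Fix also a Chern connection $\nabla_0$ on $L$. In a local holomorphic frame $e$ of $L$, write
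$$\theta=\alpha\otimes e,\qquad R=v\otimes e^{-1},\qquad \nabla_0e=a_0\otimes e .$$
Here $\alpha$ is a holomorphic one-form and $v$ is a smooth $(1,0)$-vector field with $\alpha(v)=1$. Define the $(1,0)$-form
$$a=\iota_v\,d\alpha+a_0(v)\,\alpha .$$

In another frame $e'=g^{-1}e$, we have $\alpha'=g\alpha$, $v'=g^{-1}v$ and $a_0'=a_0-dg/g$. Hence
$$a'=\Big(\iota_vd\alpha+\frac{v(g)}g\alpha-\frac{dg}g\Big)+\Big(a_0(v)-\frac{v(g)}g\Big)\alpha=a-\frac{dg}g .$$
So $\nabla e=a\otimes e$ defines a global connection with $\nabla^{0,1}=\bar\partial$. Its curvature is $da=\partial a+\bar\partial a$.

Let $w$ be a $(0,1)$-vector at $x$, and put $u=\bar\partial_wv\in T^{1,0}_xM$. Differentiating $\alpha(v)=1$ gives $\alpha(u)=0$, so $u\in D_x$. Since $\alpha$ and $d\alpha$ are holomorphic,
$$\iota_w\bar\partial a=\iota_u\,d\alpha+w\big(a_0(v)\big)\,\alpha. \tag{2.1}$$
The restriction of this covector to $D_x$ lies in the image of $d\alpha:D_x\to D_x^*$. The covectors with that property form a space of dimension $\operatorname{cl}_x(\theta)$. ∎

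**Corollary 2.2.** *Let $V\subset M$ be a compact irreducible analytic subset of dimension $k$. If $\operatorname{cl}_x(\theta)<k$ for all $x\in V$, then $L^k\cdot V=0$.*

*Proof.* We have $L^k\cdot V=\int_V(\frac i{2\pi}da)^k$. The form $da$ has no $(0,2)$-part, so the $(k,k)$-part of $(da)^k$ is $(\bar\partial a)^k$. By Proposition 2.1, this vanishes at every point of $V$. ∎

The class here is that of $\theta$ on $M$. No tangency or transversality of $V$ is assumed.

**Proposition 2.3.** *Suppose that $M$ is compact of dimension $d$ and that $L^d\ne0$. Then $d=2m+1$ is odd and $\theta\wedge(d\theta)^m$ is not identically zero. Its zero divisor $B$ satisfies*
$$B\sim K_M+(m+1)L,\qquad L^{d-1}\cdot B_i=0\quad\text{for every component }B_i\text{ of }B .$$

*Proof.* By Corollary 2.2 with $V=M$, the class equals $d$ at some point. So $d=2m+1$, and $\theta\wedge(d\theta)^m$ is a nonzero section of $K_M\otimes L^{m+1}$.

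Along $B_i$ the class is less than $d$. Since it is odd, it is at most $d-2$, which is less than $\dim B_i$. Apply Corollary 2.2 to $B_i$. ∎

In particular,
$$L^{2m}\cdot\big(K_M+(m+1)L\big)=0 .$$
This constraint is not topological. On the three-dimensional quadric, $c_3(\Omega^1(1))=0$, so there is a smooth surjection $T\to\mathcal O(1)$. Yet $L^2\cdot(K+2L)=-2$ for $L=\mathcal O(1)$.

## 3. Ample quotients, and nef and big quotients

Let $T_X\to Q$ be a quotient bundle of rank $r$, and let $\pi:P=\mathbb P(Q)\to X$ be the projection. The composition
$$\theta:\ T_P\to\pi^*T_X\to\pi^*Q\to\xi$$
is surjective. This is the tautological one-form. It defines a hyperplane field on $P$, which has dimension $d=n+r-1$.

If $\xi$ is nef and big, then $\xi^d>0$. Proposition 2.3 gives $d=2m+1$ and an effective divisor $B=\operatorname{div}(\theta\wedge(d\theta)^m)$ with
$$K_P+(m+1)\xi\sim B,\qquad \xi^{d-1}\cdot B_i=0\ \text{ for every component }B_i. \tag{3.1}$$

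### Proof of Theorem A

Since $\xi$ is ample, (3.1) forces $B=0$. So $\theta$ is a contact form on $P$, and $-K_P\sim(m+1)\xi$. If $r=1$, then $P=X$ and we are in case 1.

Suppose that $r\ge2$. On a fibre $\mathbb P^{r-1}$ of $\pi$, the bundle $-K_P$ has degree $r$ and $\xi$ has degree $1$. Hence $r=m+1$, and
$$n+r-1=2m+1=2r-1 .$$
So $n=r$, and $T_X\to Q$ is an isomorphism. Then $T_X$ is ample, and $X\cong\mathbb P^n$ by [Mor]. ∎

### Proof of Theorem C

**Step 1: $H^0(P,j\xi+B)=H^0(P,j\xi)$ for every $j\ge0$.** This is a standard consequence of (3.1) (compare [FKL]); here is a direct proof.

If it fails, there are a divisor $0\ne B'\le B$, with $B'$ effective, and an effective divisor $G\sim j\xi+B'$ that has no component in common with $B'$. Write $\xi\sim_{\mathbb Q}A+E$ with $A$ ample and $E$ effective. Let $t\ge0$ be the largest number for which $E-tB'$ is effective. Then $t$ is rational, and some component $B_1$ of $B'$ does not occur in $E-tB'$. We have
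$$(1+tj)\,\xi\sim_{\mathbb Q}A+(E-tB')+tG .$$
The last two terms are effective and do not contain $B_1$. So the nef bundle $\xi|_{B_1}$ is big, which contradicts $\xi^{d-1}\cdot B_1=0$.

**Step 2: the contraction.** We use the following form of the Kawamata–Shokurov base point free theorem. It is [Fuj, Theorem 2.1], applied to the sub-klt pair $(P,-B)$.

> Let $P$ be a projective manifold, $B$ an effective integral divisor, and $\xi$ a nef Cartier divisor. Suppose that $c\,\xi-K_P+B$ is nef and big for some integer $c>0$, and that $H^0(j\xi+B)=H^0(j\xi)$ for all $j\gg0$. Then $j\xi$ is base point free for all $j\gg0$.

The hypotheses hold by Step 1 and by $\xi-K_P+B\sim(m+2)\xi$. We obtain a birational morphism $f:P\to Z$ onto a normal projective variety. All large multiples of $\xi$ descend to $Z$, so $\xi=f^*L_Z$ for an ample line bundle $L_Z$.

**Step 3: the variety $Z$.** By (3.1), the divisor $B$ is $f$-exceptional. Pushing (3.1) forward gives $K_Z\sim-(m+1)L_Z$. The discrepancy divisor $K_P-f^*K_Z$ is exceptional and linearly equivalent to $B$, so it equals $B$. Hence $Z$ is a Fano variety with canonical singularities. Such a variety is rationally connected [Zh06], and therefore so are $P$ and $X$.

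The map $f$ is an isomorphism over an open set whose complement has codimension at least two in $Z$. On that set, $\theta$ is a contact form. It extends to $Z_{\rm reg}$ by Hartogs' theorem. The section $\theta\wedge(d\theta)^m$ of the line bundle $K_Z\otimes L_Z^{m+1}$ has no zero in codimension one, so it has no zero on $Z_{\rm reg}$. ∎

The divisor $B$ can be nonzero. For example, blow up $\mathbb P^3$ along a line transverse to a contact structure. The pulled-back form still has no zero, and $B$ is the exceptional divisor. So "ample" cannot be weakened to "nef and big" in Theorem A.

## 4. Nef quotients

We use logarithmic Akizuki–Nakano vanishing for $\mathbb Q$-divisors, which goes back to Esnault and Viehweg [EV]. The form below is the Serre dual of [AMPW, Theorem 2.1.1], with $G=D$ in the notation of that paper.

> **Vanishing theorem.** Let $Y$ be a projective manifold of dimension $n$, and let $\Gamma$ be a reduced simple normal crossing divisor. Let $A$ be an ample $\mathbb Q$-divisor such that $\lceil A\rceil-A$ is supported on $\Gamma$. Then
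> $$H^q\big(Y,\Omega^p_Y(\log\Gamma)(-\lceil A\rceil)\big)=0\qquad\text{for }p+q<n .$$

**Theorem 4.1.** *Let $(X,\Delta)$ be as in Theorem B, and let $\mu:Y\to X$ be a generically finite surjective morphism from an integral projective variety. Let $L$ be a nef line bundle on $Y$ that is a quotient of $\mu^*T_X(-\log\Delta)$. Then $\mu^*(K_X+\Delta)+L$ is not big.*

*Proof.* Put $M=\mu^*(K_X+\Delta)$, and represent $M$ and $L$ by Cartier divisors. Suppose that $M+L$ is big.

The hypotheses are preserved when $Y$ is replaced by a birational model above it. By Kodaira's lemma and resolution of singularities, we may therefore assume the following:

* $Y$ is smooth;
* there is an effective $\mathbb Q$-divisor $E$ such that $M+L-E$ is ample;
* there is a reduced simple normal crossing divisor $\Gamma$ containing $\operatorname{Supp}E$ and $\mu^{-1}(\Delta)$.

To keep ampleness on the log resolution, one adds a small exceptional divisor to $E$, as usual.

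Since $L$ is nef, $M+jL-E$ is ample for every $j\ge1$. Its round-up is $M+jL-\lfloor E\rfloor$. The vanishing theorem gives
$$H^q\big(Y,\Omega_Y^p(\log\Gamma)(-M-jL+\lfloor E\rfloor)\big)=0\qquad(j\ge1,\ p+q<n). \tag{4.1}$$

Let $\mathcal E=\mu^*\Omega^1_X(\log\Delta)$. This bundle has rank $n$ and determinant $\mathcal O_Y(M)$. The quotient map is a nowhere vanishing section $\theta\in H^0(Y,\mathcal E\otimes L)$. Pull-back of logarithmic forms gives a map
$$\delta:\mathcal E\to\Omega^1_Y(\log\Gamma),$$
which is an isomorphism at the generic point.

Define two complexes, in degrees $0\le p\le n$:
$$
\begin{aligned}
\mathcal K^p&=(\Lambda^p\mathcal E)\big(-M-(n-p)L\big), &&\text{with differential }\theta\wedge,\\
\mathcal C^p&=\Omega_Y^p(\log\Gamma)\big(-M-(n-p)L+\lfloor E\rfloor\big), &&\text{with differential }\delta(\theta)\wedge .
\end{aligned}
$$
The complex $\mathcal K$ is exact, because $\theta$ has no zero. The complex $\mathcal C$ need not be exact.

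The maps $\Lambda^p\delta$, multiplied by the canonical section of $\mathcal O_Y(\lfloor E\rfloor)$, form a morphism of complexes $\varphi:\mathcal K\to\mathcal C$. It gives a commutative square
$$
\begin{array}{ccc}
H^0(Y,\mathcal K^n)&\longrightarrow&\mathbb H^n(Y,\mathcal K)=0\\
\downarrow&&\downarrow\\
H^0(Y,\mathcal C^n)&\longrightarrow&\mathbb H^n(Y,\mathcal C).
\end{array}
$$
We have $\mathcal K^n\cong\mathcal O_Y$, and $\varphi^n$ is generically an isomorphism. So the left arrow is nonzero.

We claim that the bottom arrow is injective. Let $\mathcal C'=\mathcal C/\mathcal C^n[-n]$ be the complex formed by the terms of degree at most $n-1$. The kernel of the bottom arrow is the image of $\mathbb H^{n-1}(Y,\mathcal C')$. By (4.1) with $j=n-p$,
$$H^{n-1-p}(Y,\mathcal C^p)=0\qquad\text{for }0\le p\le n-1 .$$
Hence $\mathbb H^{n-1}(Y,\mathcal C')=0$, which proves the claim.

So the composite $H^0(Y,\mathcal K^n)\to\mathbb H^n(Y,\mathcal C)$ is nonzero. But it factors through $\mathbb H^n(Y,\mathcal K)=0$. This is a contradiction. ∎

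### Proof of Theorem B

Put $K=\rho^*(K_X+\Delta)$. We may assume that $K$ is pseudo-effective, since otherwise there is nothing to prove. We may also replace $X'$ by a smooth birational model above it, and $Q$ by its pull-back.

Let $H_0$ be ample on $X'$. We omit pull-backs to $\mathbb P(Q)$ from the notation. Since $Q$ is nef, $H=\xi+H_0$ is ample on $\mathbb P(Q)$.

**Claim.** *If $N$ is a nef $\mathbb Q$-divisor on $X'$ and $K-N$ is pseudo-effective, then*
$$(N+\xi)^n\cdot H^{r-1}=0. \tag{4.2}$$

Let $Y\subset\mathbb P(Q)$ be the intersection of $r-1$ general members of a very ample multiple of $H$. For $r=1$, take $Y=\mathbb P(Q)$. Then $Y$ is smooth and irreducible of dimension $n$, and $Y\to X'$ is surjective and generically finite. The nef line bundle $\xi|_Y$ is a quotient of the pull-back of $T_X(-\log\Delta)$.

If the number in (4.2) were positive, then $(N+\xi)|_Y$ would be nef and big. The divisor $(K-N)|_Y$ is pseudo-effective, because $Y$ dominates $X'$. So $(K+\xi)|_Y$ would be big, contradicting Theorem 4.1. This proves the claim.

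Taking $N=0$ gives $\xi^n\cdot H^{r-1}=0$, which is part 2.

For part 1, expand (4.2) in the nef classes $N$, $\xi$ and $H_0$. Every term is nonnegative, so every term vanishes. In particular,
$$0=N^{n-r+1}\cdot\xi^{r-1}\cdot H_0^{r-1}=\big(N^{n-r+1}\cdot H_0^{r-1}\big)_{X'} .$$
Thus $\nu(N)\le n-r$.

If $K_X+\Delta$ is nef, take $N=K$. If $\kappa(X,K_X+\Delta)\ge0$, choose $k$ such that the map given by $|k(K_X+\Delta)|$ has image of that dimension. After modifying $X'$, the moving part of the pulled-back linear system is base point free. Let $N$ be $1/k$ times this moving part. Then $K-N$ is $\mathbb Q$-linearly equivalent to an effective divisor, and $\nu(N)=\kappa(X,K_X+\Delta)$. ∎

## 5. The two applications

### Proof of Corollary D

Since $b_2(X)=1$, the manifold $X$ is projective. Every line bundle on it is ample, anti-ample or numerically trivial. Let $\theta:T_X\to L$ be a hyperplane field. If $L$ is ample, Theorem A gives the result. We exclude the other two cases.

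Suppose that $L^{-1}$ is ample. By [Dem02, Corollary 1], $\theta\wedge d\theta=0$, so the class is $1<n$ everywhere. Corollary 2.2 gives $L^n=0$, which is impossible.

Suppose that $L$ is numerically trivial. Then it is nef and has a flat Hermitian metric. There are three possibilities for $K_X$.

* If $K_X$ is ample, we contradict Theorem B.
* If $-K_X$ is ample, then $X$ is simply connected. So $L$ is trivial and $H^0(X,\Omega^1_X)=0$, contradicting $\theta\ne0$.
* If $K_X$ is numerically trivial, then $X$ has a Ricci-flat Kähler form $\omega$ by Yau's theorem. By the Bochner formula, $\theta$ is parallel. Using the flat metric on $L$, we obtain a parallel real $(1,1)$-form $i\,\theta\wedge\bar\theta$ of rank one. It is harmonic, and it is not proportional to $\omega$ because $n\ge2$. This contradicts $b_2(X)=1$. ∎

### Proof of Corollary E

Let $\theta:T_X\to L$ define $\mathcal F$. An invariant transverse measure is the same as a nonzero closed positive $(1,1)$-current $T$ with $T\wedge\theta=0$. Let $\tau\ne0$ be its class in $H^{1,1}(X,\mathbb R)$.

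Since $\theta$ is integrable, (2.1) shows that locally $\bar\partial a=\beta\wedge\alpha$ for a $(0,1)$-form $\beta$. Therefore $L$ has degree zero on every compact curve contained in a leaf. Moreover, for a Kähler class $h$,
$$c_1(L)^2\cdot h^{n-2}=0,\qquad c_1(L)\cdot\tau\cdot h^{n-2}=0. \tag{5.1}$$

We check that $\tau$ is nef. In a flow box, $T$ is the pull-back of a measure on a transversal, and its Lelong numbers are the masses of the atoms. Siu's decomposition therefore reads
$$T=\sum_i c_i[F_i]+T',$$
where the $F_i$ are compact leaves and all Lelong numbers of $T'$ vanish. The class of $T'$ is nef by Demailly's regularization theorem [Dem92]. Each $F_i$ is nef, because its normal bundle $L|_{F_i}$ is numerically trivial. Hence $\tau$ is nef, and $\tau^2\cdot h^{n-2}\ge0$.

By the Hodge index theorem, the form $(u,v)\mapsto u\cdot v\cdot h^{n-2}$ on $H^{1,1}(X,\mathbb R)$ has signature $(1,h^{1,1}-1)$. Together with (5.1), this gives $c_1(L)=c\,\tau$ for some real number $c$.

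If $c\ge0$, then $L$ is nef, which Theorem B excludes. So $c<0$, and $L^{-1}$ is nef and not numerically trivial. By (5.1), its numerical dimension is one. ∎
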